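\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage,enumitem,hyperref}
\setlist[enumerate]{label={\rm(\roman*)}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Spin}{Spin}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
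\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Twisted derived equivalences and the cup product on holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that twisted derived equivalent projective holomorphic symplectic varieties have isomorphic rational cohomology rings, and that an algebraic cycle induces such an isomorphism. This establishes the multiplicative Orlov conjecture of Fu and Vial for the homological motives of hyperk\"ahler varieties of every deformation type. No standard conjecture is assumed. We then disprove the Frobenius form of their conjecture: there are derived equivalent generalized Kummer fourfolds whose motives are not isomorphic as Frobenius algebra objects.
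\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Mukai's equivalence \cite{Muk} between an abelian variety and its dual reverses the grading of cohomology and turns the cup product into the Pontryagin product. The two varieties nevertheless have the same rational cohomology ring, because they are isogenous.

Hyperk\"ahler varieties admit many equivalences of a similar kind, and these naturally involve Brauer classes. For instance, Hartlieb and Shah \cite{HS1} construct twisted equivalences between Tate--Shafarevich twists of compactified Jacobians on K3 surfaces. For a general equivalence, however, no map between the varieties is available to take the place of the isogeny. The purpose of this article is to show that the cohomology ring survives all the same.

Orlov \cite{Orl} conjectured that derived equivalent varieties have isomorphic rational Chow motives. Fu and Vial proposed the following refinement, known as the multiplicative Orlov conjecture.

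\begin{conjecture}[{Cf.\ \cite{FV21}}]\label{conj}
Let $X$ and $Y$ be hyperk\"ahler varieties such that $D^b(X,\alpha)\simeq D^b(Y,\beta)$ for some $\alpha\in\Br(X)$ and $\beta\in\Br(Y)$. Then the rational Chow motives of $X$ and $Y$ are isomorphic
\begin{enumerate}
\item as algebra objects, so that $H^*(X,\Q)\simeq H^*(Y,\Q)$ as graded rings;
\item as Frobenius algebra objects.
\end{enumerate}
\end{conjecture}

The extra requirement in (ii) is that the isomorphism preserve the degree of zero-cycles. Fu and Vial proved both parts for K3 surfaces, building on work of Huybrechts \cite{Huy19}. In higher dimensions, the following is known for untwisted equivalences. The \emph{complex} cohomology rings are isomorphic, because both are identified with Hochschild cohomology, see \cite{HNW}. This isomorphism need not respect rational classes or Hodge structures. Taelman \cite{Tae} proved that the rational Hodge structures $H^k(X,\Q)$ and $H^k(Y,\Q)$ are isomorphic for each $k$. Leijnse \cite{Lei} carries Taelman's methods beyond the irreducible case, and Abuaf \cite{Abu} treats the derived invariance of the underlying homological motives of symplectic varieties. The multiplicative statement for homological motives was proved by Maulik, Shen and Yin \cite{MSY} for K3$^{[n]}$-type. They use hyperholomorphic bundles and the Lefschetz standard conjecture, both of which are available for that type.

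Our first result needs no knowledge of the deformation type, and not even irreducibility.

\begin{theorem}[{Thm.\ \ref{thm:main}}]\label{thm:main_intro}
Let $X$ and $Y$ be smooth projective complex varieties, each carrying a holomorphic symplectic form. Assume that there is an exact linear equivalence
$$D^b(X,\alpha)\simeq D^b(Y,\beta)$$
for some $\alpha\in\Br(X)$ and $\beta\in\Br(Y)$. Then there is an isomorphism of graded rings
$$\phi\colon H^*(X,\Q)\xrightarrow{\ \sim\ }H^*(Y,\Q)$$
such that $\phi$ and $\phi^{-1}$ are induced by algebraic cycles. In other words, the homological motives of $X$ and $Y$ are isomorphic as algebra objects.
\end{theorem}

In particular, $\phi$ preserves Hodge structures and identifies the rings of algebraic classes. Compact K\"ahler manifolds are formal \cite{DGMS}, so we also obtain a topological statement.

\begin{corollary}
Twisted derived equivalent hyperk\"ahler varieties have the same rational homotopy type.
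\end{corollary}

Our second result is that Conjecture \ref{conj}(ii) is false. It fails already for untwisted equivalences, and already in cohomology. Write $K_n(A)$ for the generalized Kummer variety of dimension $2n$ of an abelian surface $A$, and $\hat A$ for the dual surface.

\begin{theorem}[{Thm.\ \ref{thm:kummer}}]\label{thm:kummer_intro}
Let $A$ be an abelian surface of Picard rank one with a polarization of type $(1,5)$. The fourfolds $K_2(A)$ and $K_2(\hat A)$ are derived equivalent, and their Chow motives are isomorphic as algebra objects. However, no graded isomorphism of their rational cohomology rings preserves both the Hodge structures and the class of a point. Hence their motives are not isomorphic as Frobenius algebra objects.
\end{theorem}

The equivalence is due to Magni \cite{Mag}. The obstruction is a spinor norm, which the third cohomology group detects. We obtain infinitely many such families in dimension $2n$ whenever $n$ is even and $n+1$ is not a square. The next result shows that odd cohomology and small Picard rank are both needed for these examples.

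\begin{theorem}[{Thm.\ \ref{thm:frob}}]\label{thm:frob_intro}
Let $X$ and $Y$ be deformation equivalent hyperk\"ahler varieties of dimension $2n$ that are twisted derived equivalent, and assume that $n$ or $b_2(X)$ is odd. Suppose that $H^{\mathrm{odd}}(X,\Q)=0$, or that $\rho(X)\ge3$, or that $\NS(X)$ contains a non-zero isotropic class. Then there is a graded ring isomorphism $H^*(X,\Q)\simeq H^*(Y,\Q)$ preserving the Hodge structures and the class of a point. If $X$ satisfies the Lefschetz standard conjecture, the homological motives of $X$ and $Y$ are isomorphic as Frobenius algebra objects.
\end{theorem}

The parity assumption holds for all known deformation types. The Lefschetz standard conjecture holds for K3$^{[n]}$-type \cite{CM} and for OG10-type \cite{HS2}.

\begin{remark}
We do not prove Conjecture \ref{conj}(i) modulo rational equivalence in general. We obtain it only for generalized Kummer varieties, see Corollary \ref{cor:chow}. We also make no claim that $\phi$ preserves Chern classes.
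\end{remark}

The proof of Theorem \ref{thm:main_intro} has two parts, which follow the background material of Section \ref{sec:background}. Section \ref{sec:cup} takes up Taelman's comparison of Hochschild cohomology with the Looijenga--Lunts--Verbitsky (LLV) algebra. It shows that any element of the LLV group which makes the cohomological transform graded also makes it multiplicative, up to a scalar. In Section \ref{sec:correct} we construct such an element from divisor classes on $X$ and $Y$, by minimizing the distance between the two gradings. Dual Lefschetz operators serve only to show that the minimum is zero, so they need not be algebraic. Theorems \ref{thm:frob_intro} and \ref{thm:kummer_intro} are proved in Sections \ref{sec:frob} and \ref{sec:kummer}.

\subsection{Conventions}
Varieties are smooth, connected and projective over $\C$. A variety is \emph{symplectic} if it carries a nowhere degenerate holomorphic two-form. It is \emph{hyperk\"ahler} if, in addition, it is simply connected and $h^{2,0}=1$. In that case $q$ denotes the Beauville--Bogomolov--Fujiki form.

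We write $H(X)=H^*(X,\Q)$. A linear map $H(X)\to H(Y)$ is \emph{algebraic} if it is induced by an element of $\CH^*(X\times Y)_\Q$, possibly of mixed codimension. If such a map preserves the grading, it is induced by the component of codimension $\dim X$. The \emph{degree} of a graded ring isomorphism $\phi$ is defined by $\int_Y\phi(x)=\deg(\phi)\int_Xx$. An isomorphism of motives as algebra objects is an isomorphism of Frobenius algebra objects exactly when it has degree one \cite{FV21}.

\section{Background}\label{sec:background}

\subsection{The LLV algebra}
Let $X$ be a symplectic variety of dimension $2n$. Define operators on $H(X)_\C$ by
$$h=p+q-2n\quad\text{and}\quad\theta=q-p\qquad\text{on }H^{p,q}(X).$$
The Mukai pairing is $\langle x,y\rangle=\int_Xx^\vee y$, where $x^\vee=i^kx$ for $x\in H^k$.

For $a\in H^2$, let $e_a$ be the cup product with $a$. The class $a$ is \emph{Lefschetz} if there is an operator $f_a$ such that $(e_a,h,f_a)$ is an $\mathfrak{sl}_2$-triple. This operator is then unique. The LLV algebra $\fg=\fg(X)\subset\End H(X)$ is the Lie algebra generated by these triples for rational $a$.

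The Lefschetz classes form a Zariski open set on which $a\mapsto f_a$ is a regular map. Hence any Zariski dense set of Lefschetz classes suffices to generate $\fg$. In particular, $\fg_\C$ is obtained by the same construction from the graded ring $H(X)_\C$.

\begin{proposition}\label{prop:llv}
Let $\fg_k$ be the eigenspace of $\ad h$ on $\fg$ with eigenvalue $k$.
\begin{enumerate}
\item The Lie algebra $\fg$ is semisimple, and its elements are skew for the Mukai pairing.
\item We have $\fg=\fg_{-2}\oplus\fg_0\oplus\fg_2$ and $\fg_2=\{e_a\mid a\in H^2(X,\Q)\}$.
\item Every element of $\fg_0$ is the sum of a scalar and a derivation of $H(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Semisimplicity holds for all compact K\"ahler manifolds \cite[Sec.\ 1]{LL}. The operators $e_a$ and $h$ are skew, and then so is $f_a$ by uniqueness. For complex tori and hyperk\"ahler manifolds, (ii) and (iii) are proved in \cite[Sec.\ 3 and 4]{LL}, see also \cite{Ver}.

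In general, the decomposition theorem \cite{Bea} gives a finite \'etale Galois cover
$$\tilde X=X_0\times X_1\times\dots\times X_s\to X$$
with group $\Gamma$, where $X_0$ is abelian and the other factors are hyperk\"ahler. Calabi--Yau factors without two-forms do not occur, as $\tilde X$ is symplectic. We have $H^2(\tilde X)=\bigoplus H^2(X_j)$, and the Lie algebra $\tilde\fg=\bigoplus\fg(X_j)$ acting on $H(\tilde X)$ has properties (ii) and (iii).

Consider the classes $a\in H^2(X,\Q)$ whose pullback $\tilde a$ has Lefschetz components in all $H^2(X_j)$. They form a Zariski open set containing the ample classes. For such $a$, the operators $e_{\tilde a}$ and $f_{\tilde a}$ lie in $\tilde\fg$, commute with $\Gamma$, and restrict to $e_a$ and $f_a$ on $H(X)=H(\tilde X)^\Gamma$. Thus every element of $\fg$ is the restriction of an element of $\tilde\fg$ commuting with $\Gamma$. This gives (ii) and (iii).
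\end{proof}

Let $G=G_X\subset\mathrm{GL}(H(X))$ be the connected algebraic group over $\Q$ with Lie algebra $\fg$. It preserves the Mukai pairing. For an $\mathfrak{sl}_2$-triple $(x,k,y)$, we call
$$\exp(x)\exp(-y)\exp(x)$$
its \emph{Weyl element}. Conjugation by it sends $k$ to $-k$.

\subsection{Twisted Fourier--Mukai transforms on cohomology}
Two algebras of operators on $H(X)_\C=\bigoplus H^q(X,\Omega^p_X)$ will be compared. The first, $\cM_X$, consists of the cup products with classes in $H(X)_\C$. The second, $\cA_X$, consists of the contractions with classes in $\bigoplus H^q(X,\bigwedge^pT_X)$.

For a variety $Z$, let $I\colon\HH_*(Z)\to H(Z)_\C$ be the Hochschild--Kostant--Rosenberg isomorphism. It commutes with pullbacks and products. We use three further facts about it.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item It sends the class $[E]\in\HH_0(Z)$ of a perfect complex to $\ch(E)$ \cite{Cal}.
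\item The map $\HH_*(Z)\to\C$ induced by $R\Gamma$ is $x\mapsto\int_ZI(x)\td_Z$ \cite{Mar,Ram}.
\item The isomorphism $\td_Z^{1/2}\cdot I$ carries the image of $\HH^*(Z)$ in $\End\HH_*(Z)$ onto $\cA_Z$ \cite{CRV}.
\end{enumerate}

For trivial Brauer classes the next statement is the input of \cite{Tae}, see also \cite{MS}. We include the reduction of the twisted case to (H1)--(H3).

\begin{proposition}\label{prop:fm}
Let $X$ and $Y$ be symplectic varieties. An exact linear equivalence $\Phi\colon D^b(X,\alpha)\to D^b(Y,\beta)$ induces an algebraic isomorphism $\Phi^H\colon H(X)\to H(Y)$ with algebraic inverse. It preserves the Mukai pairing and satisfies
$$\Phi^H\theta_X=\theta_Y\Phi^H,\qquad\Phi^H\cA_X(\Phi^H)^{-1}=\cA_Y.$$
\end{proposition}

\begin{proof}
By \cite{CS}, $\Phi$ has a Fourier--Mukai kernel $\cP$. Represent $\alpha$ and $\beta$ by $\mu_r$-gerbes for a common $r$.

Let $\zeta$ be a $\mu_r$-gerbe on a variety $Z$. The gerbe $\zeta^{-1}\boxtimes\zeta$ is canonically trivial on the diagonal. This makes $\cO_\Delta$ a twisted sheaf on $Z\times Z$, and it is the diagonal bimodule of the dg category of $\zeta$-twisted perfect complexes. Thus
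$$\HH^*(Z,\zeta)=\Ext^*(\cO_\Delta,\cO_\Delta),\qquad\HH_*(Z,\zeta)=H^{-*}(Z,L\Delta^*\cO_\Delta),$$
and the first acts on the second by functoriality. These data depend only on the formal neighbourhood of $\Delta$. Since $\mu_r$ is \'etale, the trivialization of $\zeta^{-1}\boxtimes\zeta$ extends uniquely to this neighbourhood. We obtain an isomorphism
\begin{equation}\label{eq:untwist}
\bigl(\HH^*(Z,\zeta),\HH_*(Z,\zeta)\bigr)\simeq\bigl(\HH^*(Z),\HH_*(Z)\bigr)
\end{equation}
of algebras with modules.

On $\HH_*$, pullback along a morphism $g$ is induced by $L(g\times g)^*\cO_\Delta\to\cO_\Delta$, and the K\"unneth map by $\cO_\Delta\boxtimes\cO_\Delta=\cO_\Delta$. By uniqueness of the extended trivialization, \eqref{eq:untwist} commutes with both, and with isomorphisms of $\mu_r$-gerbes. It therefore also commutes with the products induced by tensor products of twisted complexes. We again write $I$ for the resulting isomorphism $\HH_*(Z,\zeta)\to H(Z)_\C$, and put $\ch(E)=I([E])$.

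If $E$ is a non-zero twisted vector bundle, then $E^{\otimes r}$ is untwisted. By (H1), $\ch(E)$ is the unique $r$-th root of the usual Chern character of $E^{\otimes r}$ with constant term $\operatorname{rk}E$. It is therefore a rational algebraic class, and $\ch(E^\vee)=\ch(E)^\vee$. The same holds for all twisted complexes, as they have finite locally free resolutions.

Now $\Phi$ is the composition of $p_X^*$, of $\cP\otimes-$, and of the pushforward from $(X\times Y,1\boxtimes\beta)$ to $(Y,\beta)$. The last functor is $R\Gamma(X,-)\otimes\mathrm{id}$. By the K\"unneth formula and (H2),
$$I\circ\HH_*(\Phi)\circ I^{-1}(x)=p_{Y*}\bigl(\ch(\cP)\cdot p_X^*(x\td_X)\bigr).$$
So the isomorphisms $\td^{1/2}\cdot I$ identify $\HH_*(\Phi)$ with the map $\Phi^H$ induced by the algebraic class $\ch(\cP)\td_{X\times Y}^{1/2}$. An equivalence preserves the action of $\HH^*$ on $\HH_*$, so \eqref{eq:untwist} and (H3) give the assertion about $\cA_X$.

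Every algebraic map commutes with $\theta$. The largest eigenvalue of $\theta$ is the dimension, so $\dim Y=\dim X=2n$. The inverse of $\Phi$ then has kernel $\cP^\vee[2n]$. Hence $(\Phi^H)^{-1}$ is induced by $\ch(\cP)^\vee\td_{X\times Y}^{1/2}$. This map is algebraic, and it is the adjoint of $\Phi^H$ for the Mukai pairing, as in \cite[Prop.\ 5.44]{Huy06}.
\end{proof}

\section{Recovering the cup product}\label{sec:cup}

We now reduce multiplicativity to a statement about gradings. The first lemma recasts the comparison of $\cA_X$ and $\cM_X$ in \cite{Tae} as a conjugation inside $G$.

\begin{lemma}\label{lem:rotate}
Let $X$ be symplectic. There is an element $w_X\in G_X(\C)$ such that
$$w_Xhw_X^{-1}=\theta,\qquad w_X\cM_Xw_X^{-1}=\cA_X.$$
\end{lemma}

\begin{proof}
By Yau's theorem, $X$ has a hyperk\"ahler metric \cite{Bea}, with K\"ahler forms $\omega_I,\omega_J,\omega_K$ and holomorphic symplectic form $\sigma=\omega_J+i\omega_K$. On the vector bundle $\bigoplus_p\Omega^p_X$, there is an $\mathfrak{sl}_2$-triple
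$$(\sigma\wedge-,\ p-n,\ \Lambda),$$
where $\Lambda$ is contraction with a constant multiple of the bivector $\sigma^{-1}$. Let $w_X$ be its Weyl element, acting on Dolbeault cohomology.

Up to a constant, $\Lambda$ is the pointwise adjoint of $\sigma\wedge-$. So it acts on harmonic forms as a multiple of $f_{\omega_J}-if_{\omega_K}$. This shows that $w_X\in G_X(\C)$. Conjugation by $w_X$ negates $p-n$ and fixes $q-n$. Hence it sends $h=(p-n)+(q-n)$ to $\theta$.

For a local one-form $\xi$, the commutator $[\Lambda,\xi\wedge-]$ is contraction with a vector field $\xi^\sharp$, and $\xi\mapsto\xi^\sharp$ is an isomorphism $\Omega_X\simeq T_X$. The operator $\xi\wedge-$ is a highest weight vector of weight one for the triple. Thus $w_X$ conjugates it to contraction with $-\xi^\sharp$. It follows that $w_X$ conjugates the action of $\bigwedge^*\Omega_X$ by wedge product to the action of $\bigwedge^*T_X$ by contraction. It commutes with wedge product by $(0,q)$-forms, so the claim follows on cohomology.
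\end{proof}

\begin{lemma}\label{lem:ring}
Let $u\colon H(X)_\C\to H(Y)_\C$ be a graded linear isomorphism with $u\cM_Xu^{-1}=\cM_Y$, and write $u(1)=c\in\C^\times$. Then $c^{-1}u$ is a ring isomorphism.
\end{lemma}

\begin{proof}
For every $x$ there is a class $y$ such that $u(xx')=y\,u(x')$ for all $x'$. Taking $x'=1$ gives $y=c^{-1}u(x)$.
\end{proof}

From now on until the end of Section \ref{sec:frob}, fix $X$, $Y$ and $\Phi^H$ as in Proposition \ref{prop:fm}. For untwisted equivalences, part (i) below is due to Taelman \cite{Tae}.

\begin{proposition}\label{prop:graded}
The following statements hold.
\begin{enumerate}
\item The map $\Phi^H$ conjugates $\fg(X)$ onto $\fg(Y)$, and $X$ and $Y$ have the same Betti numbers.
\item Every graded map $u\in\Phi^HG_X(\C)$ has the form $u=c\,\phi$, where $c=u(1)$ and $\phi$ is a ring isomorphism of degree $c^{-2}$.
\end{enumerate}
\end{proposition}

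\begin{proof}
By Proposition \ref{prop:fm} and Lemma \ref{lem:rotate}, the map $\Psi=w_Y^{-1}\Phi^Hw_X$ is graded and conjugates $\cM_X$ onto $\cM_Y$. By Lemma \ref{lem:ring}, it is a multiple of a graded ring isomorphism. So it conjugates $\fg(X)_\C$ onto $\fg(Y)_\C$, and $G_X(\C)$ onto $G_Y(\C)$. Therefore
$$\Phi^H=\Psi\cdot(\Psi^{-1}w_Y\Psi)\,w_X^{-1}\in\Psi\,G_X(\C).$$
As $\Phi^H$ is rational, this proves (i).

A map $u$ as in (ii) can thus be written as $\Psi g$, where $g\in G_X(\C)$ commutes with $h$. The centralizer of $h$ is the centralizer of a one-dimensional torus in a connected group, so it is connected. Its Lie algebra is $\fg_{0,\C}$, which normalizes $\cM_X$ by Proposition \ref{prop:llv}(iii). Hence $g$ normalizes $\cM_X$, and Lemma \ref{lem:ring} applies to $u$. Finally, $u$ preserves the Mukai pairing, so $1=\langle u(1),u([\mathrm{pt}])\rangle=c^2\deg\phi$.
\end{proof}

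\section{Correcting an equivalence by divisor classes}\label{sec:correct}

It remains to find a graded element of $\Phi^HG_X(\Q)$ that is algebraic with algebraic inverse.

Let $\fl=\fl(X)$ be the Lie algebra of those elements of $\fg(X)$ that commute with $\theta$. Recall that the Hodge group of $H(X)$ is the smallest algebraic group over $\Q$ whose complex Lie algebra contains $\theta$. It is reductive, because $H(X)$ is polarizable, and it lies in $G_X$ by Lemma \ref{lem:rotate}. The identity component $L$ of its centralizer in $G_X$ is therefore a reductive group over $\Q$, with Lie algebra $\fl$.

The triple $(e_a,h,f_a)$ of a Lefschetz class $a\in\NS(X)_\Q$ lies in $\fl$. Proposition \ref{prop:llv}(ii) and the Lefschetz theorem on $(1,1)$-classes give
\begin{equation}\label{eq:ns}
\fl\cap\fg_2=\{e_a\mid a\in\NS(X)_\Q\}.
\end{equation}

\begin{definition}
A map $u\in\Phi^HL(\Q)$ is \emph{admissible} if $u$ and $u^{-1}$ are algebraic. In that case we put $h_u=u^{-1}h_Yu$.
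\end{definition}

The map $\Phi^H$ itself is admissible. Any admissible $u$ conjugates $\fl(X)$ onto $\fl(Y)$, by Propositions \ref{prop:fm} and \ref{prop:graded}(i). Thus $h_u\in\fl$, and the eigenvalues of $\ad h_u$ on $\fl$ lie in $\{-2,0,2\}$. Applying \eqref{eq:ns} on both $X$ and $Y$, we find:
\begin{equation}\label{eq:alg}
\text{if $x\in\fl$ satisfies $[h,x]=2x$ or $[h_u,x]=2x$, then $\exp(\pm x)$ is algebraic.}
\end{equation}
Our goal is an admissible map with $h_u=h$.

\begin{lemma}\label{lem:commute}
There is an admissible map $u$ with $[h,h_u]=0$.
\end{lemma}

\begin{proof}
Put $h'=h_{\Phi^H}$. Ample classes on $X$ and $Y$ complete $h$ and $h'$ to $\mathfrak{sl}_2$-triples in $\fl$. So $h$ and $h'$ are derivatives of cocharacters of $L$ over $\Q$. Let $P$ and $P'$ be the associated parabolic subgroups. The Lie algebras of their unipotent radicals are the $2$-eigenspaces of $\ad h$ and $\ad h'$.

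We use standard facts on parabolic subgroups \cite[Sec.\ 14 and 20]{Bor}. The intersection $P\cap P'$ contains a maximal torus $T$ of $L$ defined over $\Q$. The Levi subgroup of $P$ containing $T$ is conjugate to the centralizer of $h$ by a rational point $g$ of the unipotent radical of $P$. Then $ghg^{-1}$ is central in this Levi subgroup, so it lies in the Lie algebra of $T$. In the same way, $g'h'g'^{-1}$ lies in the Lie algebra of $T$ for a rational point $g'$ of the unipotent radical of $P'$.

By \eqref{eq:alg}, the map $u=\Phi^Hg'^{-1}g$ is admissible. The operator $h_u=g^{-1}(g'h'g'^{-1})g$ commutes with $h=g^{-1}(ghg^{-1})g$.
\end{proof}

For $u$ as in the lemma, $h-h_u$ is diagonalizable with integer eigenvalues. Hence
$$D(u)=\tr\bigl((h-h_u)^2\bigr)$$
is a non-negative integer, and it vanishes only if $h_u=h$. All traces are taken on $H(X)$. Among the admissible maps with $[h,h_u]=0$, choose one that minimizes $D(u)$. Put $h'=h_u$, and let $\fl_{i,j}$ be the subspace of $\fl$ on which $\ad h=i$ and $\ad h'=j$.

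\begin{lemma}\label{lem:minimal}
We have $\fl_{2,-2}=0$.
\end{lemma}

\begin{proof}
Suppose that $0\ne x\in\fl_{2,-2}$. Then $x=\frac12[h,x]$ is a nilpotent element of the semisimple Lie algebra $[\fl,\fl]$. The graded form of the Jacobson--Morozov theorem gives an $\mathfrak{sl}_2$-triple
$$(x,k,y)\quad\text{with}\quad k\in\fl_{0,0},\quad y\in\fl_{-2,2}.$$
Indeed, start with any triple $(x,k_1,y_1)$ and let $k$ be the $(0,0)$-component of $k_1$. Then $[k,x]=2x$ and $k\in[x,\fl]$. By Morozov's lemma, $(x,k)$ extends to a triple, and its third member may be replaced by its $(-2,2)$-component.

We have $[h,x]=2x$ and $[h',y]=2y$. By \eqref{eq:alg}, the Weyl element $s\in L(\Q)$ of this triple and its inverse are algebraic. So $us$ is admissible.

Both $h-k$ and $h'+k$ commute with $x$ and $y$. In particular,
$$h_{us}=s^{-1}h's=h'+2k,$$
which commutes with $h$. Moreover, $h-h_{us}=(h-k)-(h'+k)$ commutes with $x$ and $y$, so it is orthogonal to $k=[x,y]$ for the trace form. From $h-h'=(h-h_{us})+2k$ we get
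$$D(u)=D(us)+4\tr(k^2)>D(us).$$
This contradicts the choice of $u$.
\end{proof}

The last step uses the Hodge--Riemann relations.

\begin{lemma}\label{lem:equal}
We have $h'=h$.
\end{lemma}

\begin{proof}
Let $(e,h,f)$ be the triple of an ample class on $X$. By Lemma \ref{lem:minimal}, we can write $e=x_0+x_2$ with $x_0\in\fl_{2,0}$ and $x_2\in\fl_{2,2}$. Thus
\begin{equation}\label{eq:brackets}
[h',e]=2x_2=[h',x_2].
\end{equation}
The operators $x_2$ and $e$ are cup products with divisor classes, so they commute. The Jacobi identity gives $[[x_2,f],e]=[x_2,[f,e]]=2x_2$. Hence
$$z=h'-[x_2,f]\in\fl$$
commutes with $e$ and $h$, and therefore also with $f$.

So $z$ preserves the grading, the Hodge decomposition and the Lefschetz decomposition. By Proposition \ref{prop:llv}(i), it is skew for the Poincar\'e pairing. It is then skew for the positive definite form on $H(X)_{\mathbb R}$ given by the Hodge--Riemann relations. Consequently $\tr(z^2)\le0$.

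Since $z$ commutes with $f$, we have $\tr(z[x_2,f])=0$, and so $\tr(h'z)=\tr(z^2)$. By \eqref{eq:brackets},
$$\tr(h'[x_2,f])=\tr([h',x_2]f)=\tr([h',e]f)=\tr(h'h).$$
Adding these two identities yields $\tr(h'^2)=\tr(z^2)+\tr(hh')$. As $X$ and $Y$ have the same Betti numbers, $\tr(h^2)=\tr(h'^2)$. We conclude that
$$D(u)=2\tr(h'^2)-2\tr(hh')=2\tr(z^2)\le0.$$
Hence $D(u)=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be twisted derived equivalent symplectic varieties. There is an algebraic isomorphism of graded rings $\phi\colon H(X)\to H(Y)$ with algebraic inverse.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:equal}, there is a graded admissible map $u$. By Proposition \ref{prop:graded}(ii), we have $u=c\,\phi$ with $\phi$ a ring isomorphism, and $c=u(1)$ is rational.
\end{proof}

\section{Frobenius structures on hyperk\"ahler varieties}\label{sec:frob}

The isomorphism just constructed has degree $c^{-2}$. Here we give conditions under which the degree can be made equal to one.

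\begin{theorem}\label{thm:frob}
Let $X$ and $Y$ be deformation equivalent hyperk\"ahler varieties of dimension $2n$ that are twisted derived equivalent, with $n$ or $b_2(X)$ odd. Assume one of the following:
\begin{enumerate}
\item $H^{\mathrm{odd}}(X,\Q)=0$;
\item $\rho(X)\ge3$, or $\NS(X)$ contains a non-zero isotropic class.
\end{enumerate}
Then there is a graded ring isomorphism $H(X)\simeq H(Y)$ of degree one that preserves Hodge structures. If $X$ satisfies the Lefschetz standard conjecture, it can be chosen algebraic with algebraic inverse.
\end{theorem}

\begin{proof}
Take $u=c\,\phi$ as in the proof of Theorem \ref{thm:main}. The Fujiki constants of $X$ and $Y$ agree, so $q_Y(\phi(a))^n=c^{-2}q_X(a)^n$ for all $a\in H^2(X,\Q)$. Hence $q_Y\circ\phi=\mu q_X$ for some $\mu\in\Q^\times$ with $\mu^n=c^{-2}$. If $n$ is odd, $\mu$ is a square. If $b_2(X)$ is odd, the same follows by comparing the discriminants of the isometric forms $q_X$ and $q_Y$. Write $\mu=t^2$, so that $c=\pm t^{-n}$.

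In case (i), compose $\phi$ with the ring automorphism that multiplies $H^{2k}(X,\Q)$ by $t^{-k}$.

In case (ii), there are $a,b\in\NS(X)_\Q$ with $q(a)=t\,q(b)\ne0$. This is clear if $\NS(X)_\Q$ is isotropic, since it then represents every rational number. Otherwise, apply Meyer's theorem to the indefinite form $q\perp(-tq)$, which has at least six variables.

Non-isotropic classes are Lefschetz \cite{LL,Ver}. Let $s_a,s_b\in L(\Q)$ be the Weyl elements of the triples of $a$ and $b$. They send $1$ to $a^{2n}/(2n)!$ and $b^{2n}/(2n)!$, up to a common sign. So $s_b^{-1}s_a$ is graded and sends $1$ to $t^n$. By Proposition \ref{prop:graded}(ii), the map $us_b^{-1}s_a$ is, up to sign, a ring isomorphism of degree one. It is graded and commutes with $\theta$, so it preserves Hodge structures.

Suppose finally that $X$ satisfies the Lefschetz standard conjecture. Then $f_a$ is algebraic for ample $a$, and hence, by Zariski density, for every Lefschetz class in $\NS(X)_\Q$. Thus $h$, the K\"unneth projectors and the elements $s_a^{\pm1},s_b^{\pm1}$ are algebraic.
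\end{proof}

\section{Generalized Kummer varieties of dual abelian surfaces}\label{sec:kummer}

For generalized Kummer varieties we can decide both parts of Conjecture \ref{conj}. The first part is a consequence of Theorem \ref{thm:main}.

\begin{corollary}\label{cor:chow}
If $K_n(A)$ and $K_n(B)$ are twisted derived equivalent, then their rational Chow motives are isomorphic as algebra objects.
\end{corollary}

\begin{proof}
Fu and Vial \cite{FV20} construct subrings of \emph{distinguished cycles} in the rational Chow rings of products of generalized Kummer varieties. These subrings map isomorphically onto the rings of cycles modulo numerical equivalence. They contain the diagonals and are stable under pullback and pushforward along projections.

Lift the numerical classes of $\phi$ and $\phi^{-1}$ to distinguished cycles. That the lifts are mutually inverse, unital and multiplicative amounts to identities between distinguished cycles. These hold numerically, so they hold modulo rational equivalence.
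\end{proof}

We turn to the second part. Let $n\ge2$, $m=n+1$ and $X=K_n(A)$. By \cite{Bea}, there is an orthogonal decomposition
\begin{equation}\label{eq:h2}
W=H^2(X,\Q)={\textstyle\bigwedge^2}H^1(A,\Q)\oplus\Q\delta,\qquad q(\delta)=-2m,
\end{equation}
where the first summand carries the intersection form of $A$. It is compatible with Hodge structures and with deformations of $A$ as a complex torus. The space $W$ has signature $(3,4)$ and determinant $2m$.

We have $\fg_0=\mathfrak{so}(W)\oplus\Q h$. The resulting action of $\Spin(W)$ on $H(X)$ is defined over $\Q$ and is by graded ring automorphisms of degree one. On $H^3(X,\Q)$ it is the absolutely irreducible spin representation of dimension eight. For these facts, see \cite[Sec.\ 4]{LL} and \cite{GKLR}.

Let $r_a$ denote the reflection in a non-isotropic vector $a$. The spinor norm $\sn\colon\mathrm{SO}(W)\to\Q^\times/\Q^{\times2}$ is the homomorphism with $\sn(r_ar_b)=q(a)q(b)$. Since $\dim W$ is odd, it extends to a homomorphism
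$$\nu\colon\mathrm O(W)\to\Q^\times/\Q^{\times2},\qquad\nu(g)=\sn(\det(g)\,g).$$
The map $-r_a$ is the product of the six reflections in an orthogonal basis of $a^\perp$. Hence
\begin{equation}\label{eq:nu}
\nu(-1)=1,\qquad\nu(r_a)=2m\,q(a).
\end{equation}

\begin{lemma}\label{lem:spinor}
Let $\gamma$ be a graded ring automorphism of $H(X)$ of degree one. Its restriction $\gamma_2$ to $W$ is an isometry, and $\nu(\gamma_2)=\pm1$.
\end{lemma}

\begin{proof}
The Fujiki relation gives $q\circ\gamma_2=\pm q$, and the signature excludes the minus sign. Put $\epsilon=\det\gamma_2$ and $g=\epsilon\gamma_2$, and let $s\in\Q^\times$ represent $\sn(g)$.

The two lifts $\pm\tilde g$ of $g$ to $\Spin(W)$ are defined over $\Q(\sqrt s)$. They are Galois conjugate if $s$ is not a square. As $-1\in\Spin(W)$ acts by $-1$ on $H^3$, the operator $\sqrt s\,\tilde g$ on $H^3$ is rational.

The complex ring automorphism $\gamma'=\tilde g^{-1}\gamma$ has degree one and acts by $\epsilon$ on $H^2$. It conjugates $e_a$ to $\epsilon e_a$ and $f_b$ to $\epsilon f_b$. Since these operators generate $\fg$, conjugation by $\gamma'$ is multiplication by $\epsilon^k$ on $\fg_{2k}$. In particular, $\gamma'$ commutes with $\fg_0$. By Schur's lemma, it acts on $H^3$ by a scalar $\kappa$.

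The expression $\int_Xx\,y\,a^{2n-3}$, for $x,y\in H^3$ and $a\in H^2$, is invariant under $\gamma'$. It is not identically zero, by the hard Lefschetz theorem. Hence $\kappa^2\epsilon=1$. On $H^3$, both $\gamma=\kappa\tilde g$ and $\sqrt s\,\tilde g$ are rational. So $\kappa/\sqrt s\in\Q$, which means that $s=\epsilon$ modulo squares.
\end{proof}

\begin{proposition}\label{prop:norm}
Let $A$ be an abelian surface of Picard rank one with a polarization of type $(1,d)$. Put $X=K_n(A)$ and $Y=K_n(\hat A)$. Suppose that there is a graded ring isomorphism $\phi\colon H(X)\to H(Y)$ of degree one that preserves Hodge structures. Then one of the equations
\begin{equation}\label{eq:pell}
x^2-md\,y^2=\pm d
\end{equation}
has a rational solution.
\end{proposition}

\begin{proof}
Deform $\hat A$ to $A$ through complex tori. Parallel transport gives an orientation-preserving isomorphism $\tau\colon H^1(\hat A,\Z)\to H^1(A,\Z)$. It also gives a graded ring isomorphism $H(Y)\to H(X)$ of degree one. With respect to \eqref{eq:h2}, the latter restricts to $\tau_2=\bigwedge^2\tau\oplus\mathrm{id}$. By Lemma \ref{lem:spinor}, $\tau_2\phi_2$ is an isometry and
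\begin{equation}\label{eq:first}
\nu(\tau_2\phi_2)=\pm1.
\end{equation}

The polarization $\lambda\colon A\to\hat A$ has degree $d^2$. Therefore
$$j=d^{-1}{\textstyle\bigwedge^2}\lambda^*\oplus\mathrm{id}\colon H^2(Y,\Q)\to H^2(X,\Q)$$
is a Hodge isometry. We claim that
\begin{equation}\label{eq:second}
\nu(\tau_2j^{-1})=d.
\end{equation}
Indeed, $\tau_2j^{-1}=d\bigwedge^2M\oplus\mathrm{id}$, where $M=\tau(\lambda^*)^{-1}$ has determinant $d^{-2}$. The group $\mathrm{SL}_4(\Q)$ is perfect, so $\nu$ is trivial on its image in $\mathrm O(W)$. We may thus replace $M$ by $\operatorname{diag}(1,1,d^{-1},d^{-1})$ in a basis $v_1,\dots,v_4$. The resulting isometry multiplies $v_1\wedge v_2$ by $d$ and $v_3\wedge v_4$ by $d^{-1}$. It fixes the orthogonal complement of the hyperbolic plane they span. Its spinor norm is $d$, as claimed.

Now consider the Hodge isometry $\eta=j\phi_2$ of $W$. By \eqref{eq:first} and \eqref{eq:second}, we have $\nu(\eta)=\pm d$. The transcendental part $T\subset W$ has dimension five. As this is odd, its Hodge endomorphisms form a totally real field and are self-adjoint \cite{Zar}. Hence $\eta|_T=\pm1$. By the Cartan--Dieudonn\'e theorem, $\eta$ or $-\eta$ is then a product of reflections in vectors of
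$$T^\perp=\Q\ell\oplus\Q\delta,\qquad q(\ell)=2d,$$
where $\ell$ is the class of the polarization. For $a=b\ell+b'\delta$, formula \eqref{eq:nu} gives
$$\nu(r_a)=2m(2db^2-2mb'^2)=-4\bigl((mb')^2-md\,b^2\bigr).$$
The non-zero values of $\pm(x^2-md\,y^2)$ form a subgroup of $\Q^\times$ containing the squares. So $\nu(\eta)$ lies in this subgroup, and hence so does $d$.
\end{proof}

The equivalences we need are provided by the following result.

\begin{theorem}[{Magni \cite{Mag}}]\label{thm:magni}
Let $n$ be even, and let $A$ be an abelian surface with a polarization whose exponent is prime to $n+1$. Then $D^b(K_n(A))\simeq D^b(K_n(\hat A))$.
\end{theorem}

\begin{theorem}\label{thm:kummer}
Let $n\ge2$ be even, and let $d\equiv1\pmod4$ be a prime such that $n+1$ is a quadratic non-residue modulo $d$. Let $A$ be an abelian surface of Picard rank one with a polarization of type $(1,d)$. Then:
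\begin{enumerate}
\item $K_n(A)$ and $K_n(\hat A)$ are derived equivalent, and their Chow motives are isomorphic as algebra objects;
\item there is no graded ring isomorphism $H(K_n(A))\simeq H(K_n(\hat A))$ of degree one that preserves Hodge structures.
\end{enumerate}
In particular, neither their Chow motives nor their homological motives are isomorphic as Frobenius algebra objects.
\end{theorem}

\begin{proof}
The polarization has exponent $d$, which is prime to $m=n+1$. So (i) follows from Theorem \ref{thm:magni} and Corollary \ref{cor:chow}.

For (ii), by Proposition \ref{prop:norm}, it suffices to show that \eqref{eq:pell} has no rational solution. If non-zero, $x^2$ has even $d$-adic valuation and $md\,y^2$ has odd valuation. So in any solution $y$ is a $d$-adic unit and $x$ is divisible by $d$. Dividing by $d$ gives $-my^2\equiv\pm1\pmod d$. Since $-1$ is a square modulo $d$, so is $m$. This is a contradiction.

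The last assertion follows from (ii) by taking Betti realizations.
\end{proof}

\begin{remark}
If $n+1$ is not a square, Dirichlet's theorem provides infinitely many primes $d$ as in Theorem \ref{thm:kummer}. For each of them, the theorem applies to the very general $(1,d)$-polarized abelian surface. The case $n=2$, $d=5$ is Theorem \ref{thm:kummer_intro}.
\end{remark}

\end{document}
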